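\documentclass[11pt]{amsart}
\usepackage{a4,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\gf}{\mathsf{g}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title[Extended states in negative curvature]{Absolutely continuous spectrum for ergodic random Schr\"odinger operators on negatively curved manifolds}
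\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the universal covering of a closed manifold of negative curvature, and let $V$ be a bounded stationary random potential on $X$ with finite range of dependence. We prove that $\Delta+V$ almost surely has purely absolutely continuous spectrum at all high energies. On hyperbolic space this extends, at weak disorder, to energies arbitrarily close to the bottom of the free spectrum. In both regimes the integrated density of states is locally Lipschitz, even for Bernoulli disorder.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

In the one-electron picture of a disordered solid, the difference between an insulator and a conductor is read off from the spectral type of a random Schr\"odinger operator $H^\omega=\Delta+V^\omega$. Point spectrum belongs to electrons which stay trapped, and absolutely continuous spectrum to electrons which travel through the sample. One expects trapping near the bottom of the spectrum. If the underlying space is large enough, one expects extended states at high energy or weak disorder. In Euclidean dimension at least three this is the extended states conjecture, see \cite{Sim}.

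For ergodic potentials, extended states were first established by Klein \cite{Kl}, on regular trees. Other proofs and further results are due to Aizenman, Sims and Warzel \cite{ASW}, Froese, Hasler and Spitzer \cite{FHS}, and Aizenman and Warzel \cite{AW}. There are extensions to trees of finite cone type \cite{KLW}, to Bethe strips \cite{KS} and to metric trees \cite{AISW}. All these spaces fall apart when finitely many points are removed, and the proofs analyse the resulting finite-dimensional recursion for the Green function. The hyperbolic plane admits no such recursion. Extended states have been predicted in the physics literature for negatively curved surfaces \cite{CNG} and for hyperbolic lattices \cite{CMB}.

Peyerimhoff and Veseli\'c \cite{PV} introduced ergodic random Schr\"odinger operators on coverings of compact manifolds and constructed their integrated density of states (IDS) for amenable groups. For general groups, the IDS can be defined by a trace formula, and the spectral type is non-random \cite{LPV}. Wegner estimates in this setting are proved in \cite{LPPV}. For the low energy regime outside Euclidean space see \cite{Sz} (Lifshitz tails on hyperbolic space) and \cite{SWZ} (localization on graphs of polynomial growth).

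In this paper we determine the spectral type at high energy for every closed manifold of negative curvature. To the best of our knowledge, absolutely continuous spectrum had not been proved for an alloy-type model with independent, identically distributed, non-constant couplings on any such covering, including the hyperbolic plane. We work with the following potentials.

\begin{dfn}\label{setting}
Let $X$ be the universal covering of a closed connected Riemannian manifold $M=X/\Gamma$ of dimension $n\ge2$. Let $\lambda\ge0$ and $\ell\ge1$. A jointly measurable function $V:\Omega\times X\to\RR$ is a \emph{random potential of strength $\lambda$ and range $\ell$} if
\begin{itemize}
\item $|V^\omega|\le\lambda$, and the law of $V^\omega$ is $\Gamma$-invariant;
\item the restrictions of $V^\omega$ to any two Borel sets at distance at least $\ell$ are independent.
\end{itemize}
\end{dfn}

Here $V^\omega$ is viewed as a random element of a closed ball of $L^\infty(X)$, with the weak-$*$ topology. Its law is mixing, hence ergodic. We take $\Delta\ge0$ and put $H^\omega=\Delta+V^\omega$.

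\begin{exmp}
The alloy-type potential $V^\omega(x)=\sum_{\gamma\in\Gamma}\omega_\gamma u(\gamma^{-1}x)$ of \cite{PV} is covered whenever $u$ is bounded with compact support and the $\omega_\gamma$ are bounded, independent and identically distributed. The function $u$ may change sign, and the $\omega_\gamma$ may be Bernoulli variables. Bounded random displacement models and $\Gamma$-periodic potentials are covered as well.
\end{exmp}

We begin with constant curvature. The Laplacian on hyperbolic space $\HH^n$ has spectrum $[\rho^2,\infty)$, where $\rho=(n-1)/2$.

\begin{thm}\label{main0}
Let $X=\HH^n$. For every $\varepsilon>0$ there is $\lambda_0=\lambda_0(M,\ell,\varepsilon)>0$ with the following property. For every random potential of strength $\lambda\le\lambda_0$ and range $\ell$, almost surely the spectrum of $H^\omega$ contains $(\rho^2+\varepsilon,\infty)$ and is purely absolutely continuous there.
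\end{thm}

At high energy we need neither constant curvature nor weak disorder.

\begin{thm}\label{main}
Let $M$ have negative sectional curvature. There is $C_0=C_0(M,\ell)$ with the following property. For every random potential of strength $\lambda$ and range $\ell$, almost surely the spectrum of $H^\omega$ contains $(C_0(1+\lambda^3),\infty)$ and is purely absolutely continuous there.
\end{thm}

Let $\FF$ be a bounded fundamental domain. Following \cite{LPV}, the IDS is
\[ N(E)=|\FF|^{-1}\,\EE\Tr\big(1_\FF\,1_{(-\infty,E)}(H^\omega)\,1_\FF\big). \]
Its regularity is one of the questions raised at the end of \cite{PV}.

\begin{cor}\label{ids}
On the energy intervals of Theorems \ref{main0} and \ref{main}, the function $N$ is locally Lipschitz continuous.
\end{cor}

\begin{rems}
1) Unlike a Wegner estimate, Corollary \ref{ids} assumes no regularity of the law of the potential. For comparison, the bound of Bourgain and Klein \cite{BK} for arbitrary bounded potentials on $\RR^d$, $d\le3$, is log-H\"older.

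2) Theorem \ref{main} includes $V=0$ and needs no pinching. For earlier results on the Laplacian under additional geometric hypotheses see \cite{DG}. Without a group action, negative curvature does not exclude embedded eigenvalues \cite{Don}.
\end{rems}

The proof compares the resolvent of $H^\omega$ with a slightly damped free resolvent. Their difference $K$ describes the wave reflected by the medium. We cut the exterior of a large ball into overlapping cones. As in Anderson and Schoen \cite{AS}, the cut-off functions have exponentially decaying gradients. This allows us to express $K$ through copies of itself attached to the cones, and distant copies are independent.

Three things must then be controlled. The fluctuations of the copies average out. Their means cancel, because the geodesic flow mixes exponentially fast. Their large values are handled by a functional which compares the reflected wave with the escaping flux. This functional plays the role of the hyperbolic distance in \cite{FHS}, and the idea of closing a moment inequality for such a quantity comes from that paper.

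Section 2 contains the geometry, Section 3 the deterministic resolvent estimates, and Section 4 the probabilistic argument.

\section{Cones and equidistribution of spheres}

After scaling, the sectional curvature is at most $-1$. We write $a\lesssim b$ for $a\le Cb$. The constants $C,c>0$ depend only on $M$, on $\ell$, and on a number $\tau_0$ introduced in Section 3.

For $o\in X$ let $r=r_o=d(o,\cdot)$, and let $\Sp=\Sp_o$ be the unit sphere in $T_oX$. In polar coordinates $(r,\theta)$ the metric is $dr^2+g_r$ and the volume is $\Theta\,dr\,d\theta$, where $\Theta=\Theta_o$. We use the standard symmetry $\Theta_o(y)=\Theta_y(o)$ and the comparison estimates
\begin{equation}\label{comp}
g_r\le\nabla^2r=\tfrac12\partial_rg_r\le Cg_r,\qquad \sinh^2\!r\;g_\Sp\le g_r\le e^{Cr}g_\Sp\qquad(r\ge1).
\end{equation}

\begin{lem}\label{deriv}
On $\{r\ge1\}$ we have $|\nabla^jr|+|\nabla^j\log\Theta|\le C_j$ for all $j\ge1$. If $k\ge1$ and $\chi$ is a function of $\theta$ with $|\nabla\chi|+|\nabla^2\chi|\lesssim1$ on $\{r=k\}$, then $|\nabla\chi|+|\nabla^2\chi|\lesssim e^{-(r-k)}$ for $r\ge k$.
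\end{lem}

\begin{proof}
Let $Z=\nabla r$. For a smooth function $F$, the Leibniz rule and the Ricci identities give
\[ \nabla^j(ZF)=\nabla_Z\nabla^jF+\sum_{\text{slots}}\nabla^jF(\cdot,\dots,\nabla_\cdot Z,\dots,\cdot)+\mathcal R_j. \]
Here $\mathcal R_j$ is a sum of contractions of $\nabla^iF$, $1\le i<j$, with $Z$, the curvature, and their derivatives. Up to such terms, the components of $\nabla^jF$ with $Z$ in one slot are components of $\nabla^{j-1}(ZF)$. So it suffices to bound the restriction $T$ of $\nabla^jF$ to $Z^\perp$. This bundle is parallel along rays, and \eqref{comp} gives
\[ \partial_r|T|\le-j|T|+|\nabla^j(ZF)|+|\mathcal R_j|. \]

Take first $F=r$ and $j\ge3$. Then $ZF=|\nabla r|^2=1$ is symmetric in its two factors. The two leading terms therefore occur twice, and all others involve only $\nabla^ir$ with $i<j$. The values at $r=1$ are bounded by compactness of $M$, so induction bounds $\nabla^jr$. Next take $F=\log\Theta$, for which $ZF=\operatorname{div}Z$. Finally take $F=\chi$ and $j=1,2$, where $ZF=0$, $\mathcal R_1=0$ and $|\mathcal R_2|\lesssim|\nabla\chi|$.
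\end{proof}

Fix $x_0\in X$ and $d_0>\operatorname{diam}M$. Choose smooth $\psi,\tilde\psi:X\to[0,1]$, supported in $B_{d_0}(x_0)$, with $\sum_\gamma\psi\circ\gamma^{-1}=1$ and $\tilde\psi\psi=\psi$. Put $x_\gamma=\gamma x_0$, $\psi_\gamma=\psi\circ\gamma^{-1}$ and $\tilde\psi_\gamma=\tilde\psi\circ\gamma^{-1}$. Let $\alpha:\RR\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\begin{dfn}
Let $o\in X$, let $k$ be large, and let $\Pi(r,\theta)=(k,\theta)$. The \emph{cones at radius $k$} and their cut-off functions are
\begin{gather*}
D_\gamma=\{x:\ r(x)\ge k,\ \Pi x\in B_{d_0}(x_\gamma)\},\\
\chi_\gamma=\alpha(r-k-1)\,\psi_\gamma\circ\Pi,\qquad\tilde\chi_\gamma=\alpha(r-k)\,\tilde\psi_\gamma\circ\Pi.
\end{gather*}
Let $\II=\{\gamma:D_\gamma\ne\emptyset\}$. For $\gamma\in\II$, let $\xi_\gamma\in\Sp$ be the direction of $x_\gamma$ and $a_\gamma$ the measure of the set of directions of $D_\gamma$. We write $\gamma\sim\gamma'$ if $d(D_\gamma,D_{\gamma'})<\ell$.
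\end{dfn}

Thus $\tilde\chi_\gamma\chi_\gamma=\chi_\gamma$, and $\chi_{\rm in}=1-\sum_\gamma\chi_\gamma$ is supported in $\{r\le k+2\}$.

\begin{lem}\label{cones}
\begin{itemize}
\item[a)] We have $|\II|\le e^{Ck}$, and each $\gamma$ has at most $C$ neighbours $\gamma'\sim\gamma$. In particular, the cones have bounded overlap.
\item[b)] On $D_\gamma$ we have $|r_{x_\gamma}-(r-k)|\le d_0$, and the first two derivatives of $\chi_\gamma$ and $\tilde\chi_\gamma$ are $O(e^{-(r-k)})$.
\item[c)] The ball $B_{d_0}(x_\gamma)$ is seen from $o$ under an angle $O(e^{-k})$. Moreover $a_\gamma\lesssim e^{-k}$, $\sum a_\gamma\lesssim1$, and $a_\gamma\Theta\lesssim1$ on this ball.
\end{itemize}
\end{lem}

\begin{proof}
On $\{r\ge k\}$ the map $\Pi$ is the projection onto a convex ball, so it is $1$-Lipschitz. Hence $d(D_\gamma,D_{\gamma'})\ge d(x_\gamma,x_{\gamma'})-2d_0$. Since volume grows at most exponentially, a) follows. Part b) follows from the triangle inequality and Lemma \ref{deriv}. The angle bound follows by comparison with $\HH^2$, and with a) it gives the first two bounds on $a_\gamma$. The last one holds because $D_\gamma\cap\{r\le k+1\}$ has bounded diameter and $\log\Theta$ is Lipschitz.
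\end{proof}

Let $\gf^t$ be the geodesic flow and $\mu$ the Liouville probability measure on $T^1M$. Lipschitz norms include the supremum norm. We use the following theorem of Liverani \cite{Liv}, which for surfaces is due to Dolgopyat \cite{Dol}.

\begin{thm}\label{mixing}
Let $M$ be closed and negatively curved. For Lipschitz functions $F_1,F_2$ on $T^1M$ and $t\ge0$,
\[ \Big|\int F_1\cdot F_2\circ\gf^t\,d\mu-\int F_1\,d\mu\int F_2\,d\mu\Big|\lesssim e^{-ct}\|F_1\|_\Lip\|F_2\|_\Lip. \]
\end{thm}

We pass to spheres by a version of the thickening argument of Margulis \cite{Mar}. Put $t_0=2d_0+1$.

\begin{lem}\label{equi}
Let $\varphi$ be Lipschitz on $\Sp_o$. Let $F$ be Lipschitz on $T^1M\times\RR$ and vanish for $|t|\ge t_0$. Then
\[ \iint\varphi(\theta)F(\gf^{k+t}\theta,t)\,d\theta\,dt=\int\varphi\,d\theta\iint F\,d\mu\,dt+O\big(e^{-ck}\|\varphi\|_\Lip\|F\|_\Lip\big). \]
\end{lem}

\begin{proof}
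We may assume that both norms are $1$. Extend $\varphi$ to nearby fibres by radial parallel transport. The left side equals
\[ \int_X\varphi(-\nabla r_y(o))\,F(\nabla r_o(y),r_o(y)-k)\,\Theta_y(o)^{-1}\,dy. \]
The quantities $\nabla r_y(o)$, $\nabla r_o(y)$, $r_o(y)$ and $\log\Theta_y(o)$ are uniformly Lipschitz in $o$. The measure $\Theta_y(o)^{-1}dy=dr\,d\theta$ has bounded mass on the relevant shell. So the integral changes by $O(\varepsilon)$ when $o$ moves by $\varepsilon$.

Average the centre against a smooth probability density on $B_\varepsilon(o)$ with Lipschitz norm $O(\varepsilon^{-n-1})$. For each $t$ this produces a correlation on $T^1M$. Theorem \ref{mixing} gives the main term, with total error $O(\varepsilon+\varepsilon^{-n-1}e^{-ck})$. Optimize in $\varepsilon$.
\end{proof}

The last lemma of this section says that a large sphere, seen from nearby, is almost determined by one normal vector. For $\zeta\in T^1_yX$, $|t|\le t_0$ and large $k$, let $o$ be the foot point of $\gf^{-k-t}\zeta$. We associate with $(\zeta,t,k)$ the functions
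\begin{equation}\label{local}
\beta=r_o-k,\qquad\Lambda=\log\Theta_o-\log\Theta_o(y),\qquad\chi_\gamma,\qquad\tilde\chi_\gamma,
\end{equation}
where the cut-off functions belong to $(o,k)$.

\begin{lem}\label{stable}
Let $R$ be large, $k,k'\ge R$ and $d(\zeta,\zeta')+|t-t'|\le e^{-R}$. Then the functions \eqref{local} for $(\zeta,t,k)$ and $(\zeta',t',k')$ differ by $O(e^{-cR})$ in $C^2(B_{cR}(y))$.
\end{lem}

\begin{proof}
Let $R_1$ be a small fixed multiple of $R$, and let $y_1$ be the foot point of $\gf^{-3R_1}\zeta$. For $x\in B_{R_1+1}(y)$, comparison with $\HH^2$ shows that the segment $[o,x]$ passes within $O(e^{-2R_1})$ of $y_1$. Hence
\[ \beta(x)=d(y_1,x)+t-3R_1+O(e^{-2R_1}). \]
Since $d(y_1,y_1')\le e^{CR_1-R}$, we get $\beta-\beta'=O(e^{-2R_1})$ on $B_{R_1}(y)$. Interpolation with the bounds of Lemma \ref{deriv} gives $\beta-\beta'=O(e^{-R_1})$ in $C^3(B_{R_1-1}(y))$.

Let $R_2$ be a small fixed multiple of $R_1$. By Gronwall's inequality, the flows of $\nabla\beta$ and $\nabla\beta'$ differ by $O(e^{CR_2-R_1})$ in $C^2$, for initial points in $B_{R_2}(y)$ and times of modulus at most $2R_2$. The point $\Pi x$ is obtained by flowing $x$ for time $-\beta(x)$. This proves the claim for $\chi_\gamma$ and $\tilde\chi_\gamma$.

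For $x\in B_{R_2/2}(y)$, let $\hat x$ be the point of $[o,x]$ with $\beta(\hat x)=-R_2$. Comparison gives $d(\hat x,\hat y)\lesssim e^{-R_2/2}$. Since $\log\Theta$ is Lipschitz,
\[ \Lambda(x)=\int_{[\hat x,x]}\operatorname{div}\nabla\beta-\int_{[\hat y,y]}\operatorname{div}\nabla\beta+O(e^{-R_2/2}). \]
Thus $\Lambda-\Lambda'=O(e^{-R_2/2})$ on this ball, and interpolation finishes the proof.
\end{proof}

\section{Resolvent estimates}

In polar coordinates, as an operator on $L^2(dr\,d\theta)$,
\begin{equation}\label{polar}
\Theta^{1/2}\Delta\Theta^{-1/2}=-\partial_r^2+L+Q,\qquad Q=Q_o=\Theta^{1/2}\Delta(\Theta^{-1/2}).
\end{equation}
Here $L=L(r)$ is the operator on $L^2(\Sp)$ with form $L[v]=\int|d_\theta v|_{g_r}^2\,d\theta$. By \eqref{comp}, the $r$-derivative of this form satisfies
\begin{equation}\label{Lprime}
L'[v]\le-2L[v]\qquad(r\ge1).
\end{equation}
The function $Q$ is bounded on $\{r\ge1\}$ by Lemma \ref{deriv}. On $\HH^n$ it equals $\rho^2+\rho(\rho-1)/\sinh^2r$.

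We treat both theorems at once. Fix $\tau_0>0$ and $q\in\{0,\rho^2\}$. Let $h>0$ be small and put $m=8\log(1/h)$. We assume throughout that
\begin{equation}\label{H}
\tau_0\le\tau\le h^{-3},\qquad|V|\le h\tau,\qquad|Q_o-q|\le h^2\tau\ \text{ on }\{r_o\ge m\}\text{ for all }o.
\end{equation}
For $0<\sigma\le h^{1/8}$ put
\[ z=q+(\tau+i\sigma)^2,\qquad\kappa=\tau+i(\sigma+h),\qquad z_0=q+\kappa^2, \]
\[ G=(\Delta+V-z)^{-1},\qquad G_0=(\Delta-z_0)^{-1},\qquad K=G-G_0. \]
Then $K=-G_0\tilde VG$, where $\tilde V=V+z_0-z$ satisfies $|\tilde V|\lesssim h\tau$. Also $\eta_0:=\im z_0\ge2h\tau$. Statements involving only $G_0$ hold for $\sigma=0$ too.

We use cones at a radius $k\in[k_0,2k_0]$, where $k_0=A\log(1/h)$. The number $A$ is fixed so large that
\begin{equation}\label{A}
k_0\ge4m,\qquad h^{-2C_1-3}e^{-c_1k_0}\le h.
\end{equation}
The constants $C_1$ and $c_1\le1/2$ come from Proposition \ref{free} and Lemma \ref{mean}, and they do not depend on $A$. We take $h$ small in terms of $A$, so that powers of $k$ are negligible against powers of $h$. In particular $k\im\kappa\le1$.

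We use the bilinear pairing $\langle f,u\rangle=\tau\int_Xfu$. For $x\in X$ we have the dual norms and the operator norm
\[ \|f\|_x=\|e^{r_x/4}f\|_2,\qquad\|u\|_x^*=\tau\|e^{-r_x/4}u\|_2,\qquad\|K\|_x=\sup_{\|f\|_x\le1}\|Kf\|_x^*. \]
The subscript $\gamma$ on a norm stands for $x_\gamma$. For the base point $o$ we also put
\[ W_R=\min(1,e^{-(r-R)/4}),\qquad\tn u_R^2=\int W_R^2\big(|\nabla u|^2+\tau^2|u|^2\big), \]
and we drop the index when $R=k$. Lemma \ref{cones} gives
\begin{equation}\label{comm}
\sum_\gamma\|[\Delta,\chi_\gamma]u\|_\gamma^2\lesssim\tn u^2,\qquad\sum_\gamma\|\chi_\gamma f\|_\gamma^2\lesssim\|W^{-1}f\|_2^2.
\end{equation}
Only the region $r\ge k$ is needed on the right sides, and the same bounds hold for $\tilde\chi_\gamma$. Define
\[ S_\gamma=(\Delta-z_0)\chi_\gamma G_0=\chi_\gamma+[\Delta,\chi_\gamma]G_0, \]
\[ U=e^{i\kappa r}\Theta^{-1/2},\qquad b_\gamma=\tau^{-1}[\Delta,\chi_\gamma]U. \]
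Define $\tilde S_\gamma$ and $\tilde b_\gamma$ in the same way with $\tilde\chi_\gamma$. Then $\|b_\gamma\|_\gamma^2+\|\tilde b_\gamma\|_\gamma^2\lesssim a_\gamma$.

\begin{prp}\label{free}
The operator $G_0$ has the following properties.
\begin{itemize}
\item[a)] {\bf Weighted bound:} For $R\ge1$ we have $\tn{G_0f}_R\lesssim R\|W_R^{-1}f\|_2$. Hence $\|G_0\|_o\lesssim1$ and
\[ \sum_\gamma\big(\|S_\gamma f\|_\gamma^2+\|\tilde S_\gamma f\|_\gamma^2\big)\lesssim k^2\|W^{-1}f\|_2^2. \]
\item[b)] {\bf Far field:} If $\|f\|_o\le1$, there is a function $\varphi_f$ on $\Sp$, independent of $k$, with $\|\varphi_f\|_{C^n}\le h^{-C_1}$ and
\[ \sum_\gamma\big(\|S_\gamma f-\varphi_f(\xi_\gamma)b_\gamma\|_\gamma^2+\|\tilde S_\gamma f-\varphi_f(\xi_\gamma)\tilde b_\gamma\|_\gamma^2\big)\lesssim(kh)^2. \]
In particular, $\|\tilde S_\gamma f\|_\gamma\lesssim kh$ for each single $\gamma$.
\item[c)] {\bf Flux:} If $\|f\|_o\le1$, then $\sum_\gamma\|S_\gamma f\|_\gamma^2\lesssim\im\langle\bar f,G_0f\rangle+kh$.
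\item[d)] {\bf Non-degeneracy:} There are $x\in X$ and $f$ with $\|f\|_x=1$ and $\im\langle\bar f,G_0f\rangle\ge c$.
\end{itemize}
\end{prp}

\begin{proof}
a) We use a classical energy argument, cf.\ \cite{CV}. Let $P$ be a real function with $|P|\le h^2\tau$. We claim that, for $u\in H^2(X)$ and $f=(\Delta+P-z_0)u$,
\begin{equation}\label{lap}
\tn u_R^2\lesssim R\int|f|\,(|\nabla u|+\tau|u|).
\end{equation}
By density we may assume $u\in C_c^\infty$. Take polar coordinates about a point $o'$ at distance more than $m$ from the support of $u$, and put $v=\Theta^{1/2}u$. By \eqref{polar} and \eqref{H},
\[ -v''+Lv-(\re\kappa^2)v=F,\qquad|F|\lesssim\Theta^{1/2}(|f|+\eta_0|u|). \]
Write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2(\Sp)$. The compactly supported function $\mathcal E=\|v'\|^2+\re\kappa^2\|v\|^2-L[v]$ satisfies
\[ \mathcal E'=-2\re(F,v')-L'[v]. \]
Put $j=\int|(F,v')|\,dr$. By \eqref{Lprime} we obtain $\mathcal E\le2j$ and $\int L[v]\,dr\le j$. Now integrate $\mathcal E+2L[v]$ against $\min(1,e^{-(|r_{o'}-d(o,o')|-R)/2})$. This weight dominates $W_R^2$, and $\re\kappa^2\ge\tau^2/2$, so $\tn u_R^2\lesssim Rj$. The equation for $u$ gives
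\[ \eta_0\|u\|_2^2\le\int|fu|,\qquad\|\nabla u\|_2^2\lesssim\tau^2\|u\|_2^2+\int|fu|. \]
Hence $\eta_0\|u\|_2(\|\nabla u\|_2+\|u\|_2)\lesssim\tau\int|fu|$, and \eqref{lap} follows.

The Cauchy--Schwarz inequality and \eqref{comm} now give a). The first bound of a) also holds for $(\Delta+P-z_0)^{-1}$. For later use, \eqref{lap} yields $\tn{G_0f}\lesssim(k/h)^{1/2}\|f\|_2$ as well.

b) Put $f_1=1_{\{r<m\}}f$, $P=-(Q-q)1_{\{r\ge m\}}$ and $u=(\Delta+P-z_0)^{-1}f_1$. Then $\|W^{-1}(f-f_1)\|_2\le h^2$, and a) gives $\tau\eta_0\|u\|_2^2\lesssim1$. Since $G_0f-u=G_0(f-f_1)+G_0Pu$, we get
\begin{equation}\label{close}
\tn{G_0f-u}\lesssim kh^2+(k/h)^{1/2}\,h^2\tau\,(h\tau^2)^{-1/2}\lesssim kh.
\end{equation}

In polar coordinates about $o$, the function $v=\Theta^{1/2}u$ solves $-v''+Lv=\kappa^2v$ for $r>m$. Its incoming part $v^-=v'-i\kappa v$ satisfies $(v^-)'=Lv-i\kappa v^-$. Therefore $\mathcal D=L[v]-\|v^-\|^2$ satisfies
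\[ \mathcal D'=L'[v]-2\im\kappa\,\big(L[v]+\|v^-\|^2\big)\le-2L[v]\le-2\mathcal D. \]
As $\mathcal D$ is decreasing and integrable, it is non-negative. By a), $\mathcal D\lesssim m^2$ somewhere in $(m,m+1)$. Consequently
\begin{equation}\label{rad}
\int_r^\infty\big(L[v]+\|v^-\|^2\big)\le2\int_r^\infty L[v]\le\mathcal D(r)\lesssim m^2e^{-2(r-m)}\qquad(r\ge m+1).
\end{equation}

By a) we can choose $r_1\in[3m,3m+1]$ at which $\tau^2\|v\|^2+L[v]\lesssim m^2$. Put $w=\tau e^{-i\kappa r}v$. Then $w'=\tau e^{-i\kappa r}v^-$, so \eqref{rad} gives $\|w(r)-w(r_1)\|\lesssim h$ for $r\ge r_1$. By \eqref{comp}, $\|w(r_1)\|_{H^1(\Sp)}\le h^{-C}$. Let $\varphi_f$ be the projection of $w(r_1)$ onto the spherical harmonics of degree at most $h^{-C-1}$. Then
\begin{equation}\label{phi}
\|\varphi_f\|_{C^n}\le h^{-C_1},\qquad\|w(r)-\varphi_f\|\lesssim h\quad(r\ge r_1).
\end{equation}

The difference $v_1=v-\tau^{-1}e^{i\kappa r}\varphi_f$ satisfies $\tau\|v_1\|\lesssim h$ and $v_1'=v^-+i\kappa v_1$. Also $L[v_1]\lesssim L[v]+h^{-2C_1}e^{-2r}$. By \eqref{A}, \eqref{close} and \eqref{rad}, it follows that
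\begin{equation}\label{far}
G_0f=\tau^{-1}\varphi_fU+O(kh)\quad\text{in the norm $\tn\cdot$ restricted to }\{r\ge k\}.
\end{equation}
On $D_\gamma$, both $\varphi_f-\varphi_f(\xi_\gamma)$ and $\nabla\varphi_f$ are $O(h^{-C_1}e^{-k})$. Moreover $\|W^{-1}1_{\{r\ge k\}}f\|_2\le h$. Thus \eqref{comm} gives b). The bound for a single $\gamma$ follows from $h^{-C_1}a_\gamma^{1/2}\lesssim h$.

c) By \eqref{far} and \eqref{comm}, the left side is $\lesssim\|\varphi_f\|^2+(kh)^2$. On the other hand,
\[ \im\langle\bar f_1,u\rangle=\tau\eta_0\|u\|_2^2\ge2\im\kappa\int_{r_1}^\infty e^{-2r\im\kappa}\|w\|^2\,dr\ge c\|\varphi_f\|^2-Ch^2. \]
By \eqref{close} and a), $\langle\bar f_1,u\rangle=\langle\bar f,G_0f\rangle+O(kh)$.

d) The function $u_\gamma=\tau^{-1}\chi_\gamma U$ satisfies $(\Delta-z_0)u_\gamma=b_\gamma+(Q-q)u_\gamma$. So $\|G_0b_\gamma-u_\gamma\|_2\le h\|u_\gamma\|_2$. Since $\sum\psi_\gamma^2\ge c$,
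\[ \sum_\gamma\im\langle\bar b_\gamma,G_0b_\gamma\rangle=\tau\eta_0\sum_\gamma\|G_0b_\gamma\|_2^2\gtrsim1\gtrsim\sum_\gamma\|b_\gamma\|_\gamma^2. \]
Hence a multiple of one of the $b_\gamma$ has the required property.
\end{proof}

We now introduce the quantity whose moments will be estimated. The flux of $u$ is $J(u)=(\tau\im z)^{1/2}\|u\|_2$, so that $J(Gf)^2=\im\langle\bar f,Gf\rangle$.

\begin{dfn}
Put $\delta=h^{2/5}$. The \emph{reflection size} $Y(V,x)$ is the least $y\ge0$ such that
\[ \|Kf\|_x^*\le\min(y,\delta)\|f\|_x+yJ(Gf)\qquad\text{whenever }\|f\|_x<\infty. \]
\end{dfn}

It suffices to test a countable dense set of $f$, so $Y$ is measurable in $V$. We record three properties:
\begin{equation}\label{Yprop}
Y\lesssim h\sigma^{-3/2},\qquad\|K\|_x\lesssim Y+Y^2,\qquad Y\le\|K\|_x\ \text{ if }\|K\|_x\le\delta.
\end{equation}
The first follows from $K=-G_0\tilde VG$ and $\|G_0\|\le(2\tau\sigma)^{-1}$. The second follows from $J(Gf)^2\le\|f\|_x(C\|f\|_x+\|Kf\|_x^*)$. The third is immediate.

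The next lemma replaces the recursion available on a tree.

\begin{lem}[Gluing Lemma]\label{glue}
Let $V$ and $V_\gamma$, $\gamma\in\II$, be real potentials bounded by $h\tau$, with $V_\gamma=V$ on $D_\gamma$. Let $G_\gamma$ and $K_\gamma$ be the operators for $V_\gamma$. Put $Y_\gamma=Y(V_\gamma,x_\gamma)$ and $Y^*=\max Y_\gamma$.
\begin{itemize}
\item[a)] For every $\gamma_0\in\II$,
\[ Y(V,o)\lesssim k^2\Big(\delta^{3/2}+\delta^{1/2}Y^*+\max_{\gamma\not\sim\gamma_0}Y_\gamma\Big). \]
\item[b)] If $Y^*\le\delta$ and $\|f\|_o,\|f'\|_o\le1$, then
\[ \langle f',Kf\rangle=\sum_\gamma\langle\tilde b_\gamma,K_\gamma b_\gamma\rangle\,(\varphi_f\varphi_{f'})(\xi_\gamma)+O(k^3\delta^2). \]
\end{itemize}
\end{lem}

\begin{proof}
Let $\|f\|_o\le1$ and $u=Gf$. Put
\[ f_\gamma=(\Delta+V-z)(\chi_\gamma u)=S_\gamma f+[\Delta,\chi_\gamma]Kf. \]
Since $V_\gamma=V$ on $D_\gamma$, we have $G_\gamma f_\gamma=\chi_\gamma u$ and $K_\gamma f_\gamma=-G_0\tilde V\chi_\gamma u$. The operator $G_0$ is symmetric for our pairing and $\tilde\chi_\gamma\chi_\gamma=\chi_\gamma$. So $\langle\tilde S_\gamma f',K_\gamma f_\gamma\rangle=-\langle G_0f',\tilde V\chi_\gamma u\rangle$. Summation gives the exact identity
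\begin{equation}\label{ident}
\langle f',Kf\rangle=-\langle G_0f',\tilde V\chi_{\rm in}u\rangle+\sum_\gamma\langle\tilde S_\gamma f',K_\gamma f_\gamma\rangle.
\end{equation}

Consider the finite quantities
\[ B=\tau\|WKf\|_2,\qquad\Sigma_1^2=\sum_\gamma\|f_\gamma\|_\gamma^2,\qquad\Sigma_2^2=\sum_\gamma\big(\|K_\gamma f_\gamma\|_\gamma^*\big)^2. \]
By Proposition \ref{free} a), $\tau\|Wu\|_2\lesssim k+B$. So the first term on the right of \eqref{ident} is $\lesssim kh(k+B)\|W^{-1}f'\|_2$. Taking the supremum over $\|W^{-1}f'\|_2\le1$ and absorbing $khB$, we find
\begin{equation}\label{B}
B\lesssim k^2h+k\Sigma_2.
\end{equation}
Testing the equation $(\Delta-z_0)Kf=-\tilde Vu$ against $W^2\overline{Kf}$ gives $\tn{Kf}\lesssim B+kh$. Hence, by \eqref{comm},
\begin{equation}\label{diff}
\Big(\sum_\gamma\|f_\gamma-S_\gamma f\|_\gamma^2\Big)^{1/2}\lesssim B+kh.
\end{equation}

a) Write $J=J(u)$. Since $\sum\chi_\gamma^2\le1$, we have $\sum J(G_\gamma f_\gamma)^2\le J^2$. The definition of $Y_\gamma$ therefore gives $\Sigma_2\le\delta\Sigma_1+Y^*J$. Also $\im\langle\bar f,G_0f\rangle\le J^2+B$. So Proposition \ref{free} c) and \eqref{diff} give
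\[ \Sigma_1\lesssim J+B^{1/2}+B+(kh)^{1/2}\lesssim J+\delta^{1/2}+\delta^{-1/2}B. \]
Insert these bounds in \eqref{B} and absorb the term $k\delta^{1/2}B$. We obtain, successively,
\begin{gather*}
B\lesssim k\delta^{3/2}+k(\delta+Y^*)J,\qquad\Sigma_1\lesssim\delta^{1/2}+(1+k\delta^{-1/2}Y^*)J,\\
\Sigma_2\lesssim\delta^{3/2}+(\delta+Y^*)J.
\end{gather*}

Now use \eqref{ident} with $\|f'\|_o\le1$, and put $Y'=\max_{\gamma\not\sim\gamma_0}Y_\gamma$. For the boundedly many $\gamma\sim\gamma_0$ we use $\|\tilde S_\gamma f'\|_\gamma\lesssim kh$. For the others we use the definition of $Y_\gamma$. This gives
\begin{align*}
\|Kf\|_o^*&\lesssim kh(k+B+\Sigma_2)+k\big(\min(Y',\delta)\Sigma_1+Y'J\big)\\
&\lesssim k\delta^{3/2}+k^2\big(\delta^{3/2}+\delta^{1/2}Y^*+Y'\big)J.
\end{align*}
Since $Ck\delta^{3/2}\le\delta$, this proves a).

b) Here $\|K_\gamma\|_\gamma\lesssim\delta$ by \eqref{Yprop}. So $\Sigma_2\lesssim\delta\Sigma_1\lesssim\delta(k+B)$, and \eqref{B} gives $B\lesssim k^2\delta$. The first term in \eqref{ident} is then $O(k^2h)$. By \eqref{diff}, replacing $f_\gamma$ by $S_\gamma f$ in the sum costs $O(k^3\delta^2)$. Replacing $S_\gamma f$ and $\tilde S_\gamma f'$ according to Proposition \ref{free} b) costs $O(k^2h\delta)$.
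\end{proof}

The final lemma will be applied to the mean of $K$. It shows that the wave reflected by a $\Gamma$-invariant operator depends on the radius $k$ only through the phase $e^{2i\kappa k}$.

\begin{lem}\label{mean}
Let $\bar K$ be a bounded operator which commutes with $\Gamma$ and satisfies $\|\bar K\|_x\lesssim1$ for all $x$. Using the cones at radius $k$, put
\[ I_k(\varphi)=\sum_\gamma\langle\tilde b_\gamma,\bar Kb_\gamma\rangle\,\varphi(\xi_\gamma). \]
There is $c_1\in(0,1/2]$, depending only on $M$, such that for $k,k'\in[k_0,2k_0]$,
\[ \big|e^{-2i\kappa k}I_k(\varphi)-e^{-2i\kappa k'}I_{k'}(\varphi)\big|\lesssim\tau e^{-c_1k_0}\|\varphi\|_\Lip. \]
\end{lem}

\begin{proof}
For $\zeta\in T^1_yX$ and $|t|\le t_0$, take the functions \eqref{local} and put $\hat U=\tau^{-1}e^{i\kappa\beta-\Lambda/2}$. Define
\[ F_k(\zeta,t)=\frac1{|M|}\sum_\gamma\psi_\gamma(y)\,\big\langle[\Delta,\tilde\chi_\gamma]\hat U,\ \bar K[\Delta,\chi_\gamma]\hat U\big\rangle. \]
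This function is $\Gamma$-invariant and vanishes for $|t|\ge2d_0$, so we regard it as a function on $T^1M\times\RR$. The pairing in it equals $e^{-2i\kappa k}\Theta_o(y)\langle\tilde b_\gamma,\bar Kb_\gamma\rangle$, where $o$ is the foot point of $\gf^{-k-t}\zeta$.

Insert $1=|M|^{-1}\int\psi_\gamma(y)\,dy$ in each term of $I_k$, and replace $\xi_\gamma$ by the direction of $y$. Since $\sum|\langle\tilde b_\gamma,\bar Kb_\gamma\rangle|\lesssim\sum a_\gamma\lesssim1$, polar coordinates give
\begin{equation}\label{Ik}
e^{-2i\kappa k}I_k(\varphi)=\iint\varphi(\theta)F_k(\gf^{k+t}\theta,t)\,d\theta\,dt+O(e^{-k}\|\varphi\|_\Lip).
\end{equation}

Suppose $\psi_\gamma(y)\ne0$. By Lemma \ref{cones} b) and c), $\|[\Delta,\chi_\gamma]\hat U\|_y\lesssim1$, and the part outside $B_{R'}(y)$ has norm $O(e^{-R'/2})$. The same holds for $\tilde\chi_\gamma$. In particular $|F_k|\lesssim1$.

Let two triples be as in Lemma \ref{stable}, and let $R'$ be a small fixed multiple of $R$. On $B_{R'}(y)$, the corresponding functions $[\Delta,\chi_\gamma]\hat U$ differ by $O(\tau e^{CR'-cR})$ in the norm $\|\cdot\|_y$, and likewise for $\tilde\chi_\gamma$. Thus, for large $R\le k_0$ and a smaller $c$,
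\[ |F_k(\zeta,t)-F_{k'}(\zeta',t')|\lesssim\tau e^{-cR}\quad\text{if }d(\zeta,\zeta')+|t-t'|\le e^{-R}. \]
Mollify $F_k$ at scale $e^{-R}$. This gives a single function $F$, with $\|F\|_\Lip\lesssim e^R$, which is within $O(\tau e^{-cR})$ of both $F_k$ and $F_{k'}$. Substitute it in \eqref{Ik} and apply Lemma \ref{equi}. The main terms for $k$ and $k'$ coincide, and the errors are $O((\tau e^{-cR}+e^{R-ck_0})\|\varphi\|_\Lip)$. Take for $R$ a small fixed multiple of $k_0$.
\end{proof}

\section{Proof of the main theorems}

Let $V$ now be a random potential of range $\ell$ satisfying \eqref{H}. By Lemma \ref{cones} a), $|\II|\le h^{-CA}$. We can therefore fix $p\ge40(C_1+1)$, independently of $h$, with $|\II|^{2/p}\le h^{-1/20}$. Put
\[ s(\sigma)=\sup_{x\in X}\big(\EE\,Y(V,x)^p\big)^{1/p}. \]

\begin{prp}\label{boot}
There is $h_0=h_0(M,\ell,\tau_0)>0$ such that \eqref{H} and $h\le h_0$ imply $s(\sigma)\le h^{1/2}$ for all $0<\sigma\le h^{1/8}$. In particular, $\EE\|K\|_x^2\lesssim h$ for all $x$ and all such $\sigma$.
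\end{prp}

\begin{proof}
The last assertion follows from the first and \eqref{Yprop}.

\emph{Step 1: a continuity argument.} By \eqref{Yprop}, $s(h^{1/8})\lesssim h^{13/16}$. Let $\sigma,\sigma'$ lie in a compact subinterval of $(0,h^{1/8}]$, and mark the objects for $\sigma'$ by primes. From $G=(1+(z-z')G)G'$ and $K=-G_0\tilde VG$ we obtain
\[ \|(K'-K)f\|_x^*+|J(Gf)-J'(G'f)|\le C'|\sigma-\sigma'|\,J'(G'f), \]
with $C'$ independent of $V$, $x$ and $f$. So $Y'\le Y+C'|\sigma-\sigma'|(1+Y)$, and $s$ is continuous. It therefore suffices to show that $s(\sigma)\le h^{1/2}$ implies $s(\sigma)\le\frac12h^{1/2}$. We assume $s=s(\sigma)\le h^{1/2}$ and fix $o\in X$.

\emph{Step 2: independent copies.} Fix $k\in[k_0,2k_0]$. Given $V$, draw potentials $V_\gamma$, $\gamma\in\II$, independently, each from the conditional law of $V$ given $V|_{D_\gamma}$. Each $V_\gamma$ has the law of $V$ and agrees with $V$ on $D_\gamma$. Any family of $V_\gamma$ with pairwise non-neighbouring indices is independent. By Lemma \ref{cones} a), $\II$ splits into boundedly many such families.

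We use the notation of Lemma \ref{glue}, and let $\GG$ be the event $\{Y^*\le\delta\}$. Markov's inequality gives
\begin{equation}\label{bad}
\PP(Y_\gamma>\delta)\le(s/\delta)^p\le h^{p/10},\qquad\PP(\GG^c)\le h^{p/20}.
\end{equation}

\emph{Step 3: the event $\GG^c$.} Apply Lemma \ref{glue} a) with an index $\gamma_0$ for which $Y_{\gamma_0}>\delta$. This gives
\[ 1_{\GG^c}Y(V,o)\lesssim k^2\Big(\delta^{3/2}+\delta^{1/2}Y^*+\max_{\gamma\not\sim\gamma'}1_{\{Y_{\gamma'}>\delta\}}Y_\gamma\Big). \]
The two factors under the maximum are independent. Bounding maxima by $\ell^p$-sums, we get
\begin{equation}\label{badpart}
\|1_{\GG^c}Y(V,o)\|_{L^p}\lesssim k^2\Big(\delta^{3/2}+|\II|^{1/p}\delta^{1/2}s+|\II|^{2/p}\frac{s^2}\delta\Big)\lesssim k^2h^{11/20}.
\end{equation}

\emph{Step 4: the fluctuations.} Let $\nu$ be the random complex measure on $\Sp$ defined by
\[ \nu(\varphi)=\sum_\gamma1_{\{Y_\gamma\le\delta\}}\langle\tilde b_\gamma,K_\gamma b_\gamma\rangle\,\varphi(\xi_\gamma). \]
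Its coefficients are $O(a_\gamma)$, and point masses are bounded in the Hilbert space $H^{-n}(\Sp)$. Independent centred Hilbert space valued variables with $\|Z_j\|\le t_j$ satisfy the Marcinkiewicz--Zygmund inequality $\|\sum Z_j\|_{L^p}\le C_p(\sum t_j^2)^{1/2}$. We apply it to each family from Step 2. Since $\sum a_\gamma^2\lesssim e^{-k}$, \eqref{A} shows that
\begin{equation}\label{fluct}
\Xi:=h^{-2C_1}\|\nu-\EE\nu\|_{H^{-n}(\Sp)}\quad\text{satisfies}\quad\|\Xi\|_{L^p}\lesssim C_ph.
\end{equation}
Let $\|f\|_o,\|f'\|_o\le1$ and $\varphi=\varphi_f\varphi_{f'}$, so that $\|\varphi\|_{C^n}\lesssim h^{-2C_1}$. Lemma \ref{glue} b) says that
\begin{equation}\label{lin}
\langle f',Kf\rangle=\nu(\varphi)+O(k^3\delta^2)\qquad\text{on }\GG.
\end{equation}

\emph{Step 5: the mean.} The operator $\bar K=\EE K=\EE K_\gamma$ commutes with $\Gamma$, and $\|\bar K\|_x\lesssim1$ by \eqref{Yprop}. From \eqref{Yprop}, \eqref{bad} and the Cauchy--Schwarz inequality,
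\[ \EE\big(1_{\GG^c}\|K\|_o\big)\lesssim h^{p/40},\qquad\EE\big(1_{\{Y_\gamma>\delta\}}\|K_\gamma\|_\gamma\big)\lesssim h^{p/20}. \]
Also $\EE(1_{\GG^c}|\nu(\varphi)|)\lesssim h^{p/20-2C_1}$. Taking expectations in \eqref{lin} and using the choice of $p$, we obtain
\begin{equation}\label{expect}
\langle f',\bar Kf\rangle=\EE\nu(\varphi)+O(k^3\delta^2),\qquad\EE\nu(\varphi)=I_k(\varphi)+O(h).
\end{equation}

This holds for every $k\in[k_0,2k_0]$, while $\bar K$ and $\varphi$ do not depend on $k$. Take $k=k_0$ and $k'=k_0+\pi/(2\tau)$. Then \eqref{expect} gives $I_{k'}(\varphi)=I_k(\varphi)+O(k^3\delta^2)$. But Lemma \ref{mean} and \eqref{A} give
\[ I_{k'}(\varphi)=-e^{-\pi\im\kappa/\tau}I_k(\varphi)+O(h). \]
The signs are opposite, so $I_k(\varphi)=O(k^3\delta^2)$. Hence $\EE\nu(\varphi)=O(k^3\delta^2)$, uniformly in $f$ and $f'$.

\emph{Step 6: conclusion.} Keep $k=k_0$. By \eqref{lin} and Step 5, $\|K\|_o\lesssim k^3\delta^2+\Xi$ on $\GG$. On this event we also have $Y(V,o)\lesssim k^2\|K\|_o$. Indeed, this follows from \eqref{Yprop} if $\|K\|_o\le\delta$. Otherwise it follows from the bound $Y(V,o)\lesssim k^2\delta$ of Lemma \ref{glue} a). Together with \eqref{badpart} and \eqref{fluct}, we obtain
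\[ \|Y(V,o)\|_{L^p}\lesssim k^2h^{11/20}+k^5h^{4/5}+C_pk^2h. \]
Since $k=A\log(1/h)$ and $o$ was arbitrary, $s\le\frac12h^{1/2}$ for small $h$.
\end{proof}

We pass from the resolvent to the spectrum by the following criterion, see \cite[Theorem 4.1]{Kl}.

\begin{lem}[Klein]\label{klein}
Let $\mu_0$ be a finite measure on $\RR$ with Stieltjes transform $F$, and let $I$ be a bounded open interval. If $\liminf_{\eta\downarrow0}\int_I|F(E+i\eta)|^2\,dE<\infty$, then $\mu_0$ is absolutely continuous on $I$.
\end{lem}

\begin{proof}[Proof of Theorems \ref{main0} and \ref{main}]
We first verify \eqref{H}, with $h\le h_0$, near a given energy $E_*$. We let $\tau$ vary within a factor $2$ of $(E_*-q)^{1/2}$.

For Theorem \ref{main}, take $q=0$, $\tau_0=1$ and $h=(4E_*)^{-1/6}$. Then $\tau\le h^{-3}$, $h\tau\gtrsim E_*^{1/3}$ and $h^2\tau\gtrsim E_*^{1/6}$. Since $Q$ is bounded, all requirements hold if $E_*>C_0(1+\lambda^3)$ and $C_0$ is large.

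For Theorem \ref{main0}, we may assume $\lambda\le1$. By the previous case it remains to treat $\rho^2+\varepsilon<E_*\le2C_0$. Take $q=\rho^2$ and $\tau_0=\sqrt\varepsilon/2$. Here $|Q-q|\lesssim e^{-2m}=h^{16}$ on $\{r\ge m\}$. So \eqref{H} holds with one small $h$ for all these energies, provided $\lambda\le\lambda_0:=\min(1,h\tau_0)$.

In both cases $E_*$ has a neighbourhood $I$ such that Proposition \ref{boot} applies to $z=E+i\eta$ for all $E\in I$ and all small $\eta>0$. Since $\|G_0\|_o\lesssim1$, for these $z$ we have
\begin{equation}\label{final}
\EE\,\|(H^\omega-z)^{-1}\|_o^2\lesssim1.
\end{equation}
Let $\mathcal C\subset C_c(X)$ be countable, $\Gamma$-invariant and dense for $\|\cdot\|_o$. By \eqref{final} and the theorems of Fubini and Fatou, the spectral measure of each $f\in\mathcal C$ almost surely satisfies the hypothesis of Lemma \ref{klein} on $I$. Countably many such intervals cover the energy range. So almost surely $H^\omega$ has no singular spectrum in that range.

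It remains to show that the spectrum fills the range. Fix $E\in I$ and apply Proposition \ref{free} d) with $\sigma=0$. By density and the continuity of $G_0$ in $z$, there are $x\in X$ and a non-zero $f\in\mathcal C$ with $\im\langle\bar f,G_0f\rangle\ge\frac c2\|f\|_x^2$ for all small $\eta$. We may assume $h_0$ so small that Proposition \ref{boot} gives $\PP(\|K\|_x\le c/4)\ge1/2$. Then
\[ \limsup_{j\to\infty}\ \im\int\bar f\,(H^\omega-E-i/j)^{-1}f>0 \]
with probability at least $1/2$. The event that this holds for some $f\in\mathcal C$ is $\Gamma$-invariant, so it has probability one. By Fubini's theorem, almost surely, for almost every $E\in I$ the spectral measure of some $f\in\mathcal C$ has positive density at $E$. Hence $I$ lies in the spectrum.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ids}]
Let $P^\omega$ be the spectral projection of $H^\omega$ for $[E-\eta,E+\eta]$. Then $P^\omega\le2\eta\im(H^\omega-E-i\eta)^{-1}$. The kernel of $e^{-H^\omega}$ is at most $e^\lambda$ times the free heat kernel, which has Gaussian decay \cite{LY}. So the Hilbert--Schmidt norm of $e^{r/4}e^{-H^\omega}1_\FF$ is bounded uniformly in $\omega$. Moreover,
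\[ \Tr(1_\FF P^\omega1_\FF)\le e^{2(E+\eta)}\,\|e^{r/4}e^{-H^\omega}1_\FF\|_{\rm HS}^2\,\|e^{-r/4}P^\omega e^{-r/4}\|. \]
By \eqref{final}, the expectation of the right side is $O(\eta)$, locally uniformly in $E$.
\end{proof}

\section{Discussion}

The proof uses negative curvature in an essential way and says nothing about Euclidean space. There the gradient of a conical cut-off function decays only like $1/r$, and the geodesic flow of a torus does not mix.

We have not treated the bottom of the spectrum. For strong disorder one expects localization there. Together with Theorem \ref{main}, this would exhibit both spectral types for a single operator. The threshold $C_0(1+\lambda^3)$ has not been optimized, and our argument does not locate a mobility edge. In variable curvature it also leaves open the case of weak disorder at moderate energies, because the function $Q$ in \eqref{polar} is then no longer a small perturbation.

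Two further models seem worth studying by this method. One is the Laplacian of a random metric, proposed in \cite{PV}. The other is the Anderson model on the Cayley graph of a hyperbolic group. The identity \eqref{ident} is algebraic and has a counterpart in both cases. The main task would be to find substitutes for Proposition \ref{free} and Lemma \ref{mean}.

\begin{thebibliography}{AISW-21}

\bibitem[ASW-06]{ASW} M. Aizenman, R. Sims and S. Warzel. {\em Stability of the absolutely continuous spectrum of random Schr\"odinger operators on tree graphs}. Probab. Theory Related Fields, 136:363--394, 2006.

\bibitem[AW-13]{AW} M. Aizenman and S. Warzel. {\em Resonant delocalization for random Schr\"odinger operators on tree graphs}. J. Eur. Math. Soc., 15:1167--1222, 2013.

\bibitem[AISW-21]{AISW} N. Anantharaman, M. Ingremeau, M. Sabri and B. Winn. {\em Absolutely continuous spectrum for quantum trees}. Commun. Math. Phys., 383:537--594, 2021.

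\bibitem[AS-85]{AS} M.~T. Anderson and R. Schoen. {\em Positive harmonic functions on complete manifolds of negative curvature}. Ann. of Math., 121:429--461, 1985.

\bibitem[BK-13]{BK} J. Bourgain and A. Klein. {\em Bounds on the density of states for Schr\"odinger operators}. Invent. Math., 194:41--72, 2013.

\bibitem[CV-02]{CV} F. Cardoso and G. Vodev. {\em Uniform estimates of the resolvent of the Laplace--Beltrami operator on infinite volume Riemannian manifolds II}. Ann. Henri Poincar\'e, 3:673--691, 2002.

\bibitem[CMB-24]{CMB} A. Chen, J. Maciejko and I. Boettcher. {\em Anderson localization transition in disordered hyperbolic lattices}. Phys. Rev. Lett., 133:066101, 2024.

\bibitem[CNG-25]{CNG} J.~B. Curtis, P. Narang and V. Galitski. {\em Absence of weak localization on negative curvature surfaces}. Phys. Rev. Lett., 134:076301, 2025.

\bibitem[Dol-98]{Dol} D. Dolgopyat. {\em On decay of correlations in Anosov flows}. Ann. of Math., 147:357--390, 1998.

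\bibitem[Don-90]{Don} H. Donnelly. {\em Negative curvature and embedded eigenvalues}. Math. Z., 203:301--308, 1990.

\bibitem[DG-92]{DG} H. Donnelly and N. Garofalo. {\em Riemannian manifolds whose Laplacians have purely continuous spectrum}. Math. Ann., 293:143--161, 1992.

\bibitem[FHS-07]{FHS} R. Froese, D. Hasler and W. Spitzer. {\em Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem}. Commun. Math. Phys., 269:239--257, 2007.

\bibitem[KLW-12]{KLW} M. Keller, D. Lenz and S. Warzel. {\em Absolutely continuous spectrum for random operators on trees of finite cone type}. J. Anal. Math., 118:363--396, 2012.

\bibitem[Kl-98]{Kl} A. Klein. {\em Extended states in the Anderson model on the Bethe lattice}. Adv. Math., 133:163--184, 1998.

\bibitem[KS-12]{KS} A. Klein and C. Sadel. {\em Absolutely continuous spectrum for random Schr\"odinger operators on the Bethe strip}. Math. Nachr., 285:5--26, 2012.

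\bibitem[LPPV-08]{LPPV} D. Lenz, N. Peyerimhoff, O. Post and I. Veseli\'c. {\em Continuity properties of the integrated density of states on manifolds}. Jpn. J. Math., 3:121--161, 2008.

\bibitem[LPV-07]{LPV} D. Lenz, N. Peyerimhoff and I. Veseli\'c. {\em Groupoids, von Neumann algebras and the integrated density of states}. Math. Phys. Anal. Geom., 10:1--41, 2007.

\bibitem[LY-86]{LY} P. Li and S.~T. Yau. {\em On the parabolic kernel of the Schr\"odinger operator}. Acta Math., 156:153--201, 1986.

\bibitem[Liv-04]{Liv} C. Liverani. {\em On contact Anosov flows}. Ann. of Math., 159:1275--1312, 2004.

\bibitem[Mar-04]{Mar} G.~A. Margulis. {\em On Some Aspects of the Theory of Anosov Systems}. Springer, Berlin, 2004.

\bibitem[PV-02]{PV} N. Peyerimhoff and I. Veseli\'c. {\em Integrated density of states for ergodic random Schr\"odinger operators on manifolds}. Geom. Dedicata, 91:117--135, 2002.

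\bibitem[SWZ-26]{SWZ} L. Shou, W. Wang and S. Zhang. {\em Edge localization and Lifshitz tails for graphs with Ahlfors regular volume growth}. arXiv:2604.01584, 2026.

\bibitem[Sim-00]{Sim} B. Simon. {\em Schr\"odinger operators in the twenty-first century}. In Mathematical Physics 2000, 283--288. Imperial College Press, London, 2000.

\bibitem[Sz-89]{Sz} A.-S. Sznitman. {\em Lifschitz tail and Wiener sausage on hyperbolic space}. Comm. Pure Appl. Math., 42:1033--1065, 1989.

\end{thebibliography}
\end{document}
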